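\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\title{On the Fractal Weyl Law for Zeros of Ruelle Zeta-Functions\thanks{
AMS Subject Classification 37C30, 37F10, 81Q50. Keywords:
Zeta function, Ruelle operator, Resonance, Fractal Weyl law, Julia set}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\begin{document}
\maketitle
\begin{abstract}
We prove the fractal Weyl law for the zeta-functions of explicit real
analytic hyperbolic flows, with every exponent between $1$ and $2$, and
for a family of open quantum baker's maps. For $z\mapsto z^2+c$ with
large negative $c$, and for hyperbolic surfaces with three wide funnels,
we prove the conjectured lower bound up to heights exponentially large
in the expansion factor.
\end{abstract}

Let $f$ be an expanding map of a Cantor set $J\subset{\bf R}$ with $d$
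analytic inverse branches $\phi_b$, and let $\tau$ be a positive analytic
function on $J$. We assume that $\phi_b$ and $\tau_b=\tau\circ\phi_b$ are
holomorphic near the closure of the disk $\Omega=\{z:|z|<2\}$, and that
$\phi_b(\bar\Omega)\subset\Omega$. The Ruelle operator
$$L_sg=\sum_b e^{-s\tau_b}\,g\circ\phi_b$$
is of trace class on the Hardy space $H$ of $\Omega$, with the norm
$\|\sum g_j(z/2)^j\|^2=\sum|g_j|^2$. Its determinant $Z(s)=\det(1-L_s)$
is entire, and for $\Re s\cdot\min\tau>\log d$ we have \cite{Ru}
\begin{equation}
\label{trace}
Z(s)=\exp\left(-\sum_{m=1}^\infty\frac1m\sum_{f^m(x)=x}
\frac{e^{-s(\tau(x)+\ldots+\tau(f^{m-1}(x)))}}{1-1/(f^m)'(x)}\right).
\end{equation}
In particular $Z$ has no zeros in this half-plane. We write
$N(\sigma;t_1,t_2)$ for the number of zeros with $\Re s\geq\sigma$ and
$t_1\leq\Im s\leq t_2$, counted with multiplicity. We denote by $\delta$
the Hausdorff dimension of $J$, and by $\bar\tau$ the mean of $\tau$
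with respect to the measure of maximal entropy.

The basic example is $f(z)=z^2+c$, $c<-2$, with $\tau=\log|f'|$. At $s=2$
the function $\det(1-\lambda L_s)$ is given by an explicit series
\cite{LSY}, and Eremenko, Levin and Sodin \cite{ELS} used this series to
find the limit distribution of its zeros as $c\to-2$. No such formula is
available for general $s$, and the main question about the zeros of $Z$
is how many of them lie in a vertical strip. Strain and Zworski \cite{SZ}
proved that $N(\sigma;0,T)=O(T^{1+\delta})$, and their computations
indicate that this bound is attained.

The assertion that
\begin{equation}
\label{fwl}
N(\sigma;0,T)\asymp T^{1+\delta}
\end{equation}
in sufficiently wide strips is called the {\em fractal Weyl law}. It is
expected for chaotic open systems in general \cite{LSZ}. Upper bounds of
this form go back to Sj\"ostrand \cite{Sj}. They are known for Selberg
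zeta-functions \cite{GLZ}, for hyperbolic rational maps \cite{Ch}, for
Ruelle operators with a general $\tau$ \cite{AFW}, and for open quantum
maps \cite{DJ,Li}. The published lower bounds for $N(\sigma;0,T)$ known
to us grow at most linearly in $T$ \cite{GZ,Ch}, which is what a single
periodic orbit produces. The matching lower bound has been proved for
an exactly solvable model, the Walsh quantization of the baker's map
\cite{NZ}.

We are going to prove (\ref{fwl}) for an open set of analytic functions
$\tau$ over affine Cantor sets, and every $\delta\in(0,1)$ will occur
(Theorem 1). On suitable ranges of heights we obtain an asymptotic
formula with a remainder. The same method gives the lower bound for
$z^2+c$ up to the height $e^{\sqrt{|c|}}$ (Theorem 2), and for
resonances of hyperbolic surfaces in a similar range (Theorem 3). It
also gives the exact law for open baker's maps in the Fourier
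quantization (Theorem 4). For a fixed $c$ or a fixed surface, the law
(\ref{fwl}) as $T\to\infty$ remains open.

Following \cite{GLZ,SZ}, we let $L_s$ act on a cover of $J$ by disks of
size about $1/|s|$. Our observation is that on this cover $L_s$ is close
to a matrix which becomes block diagonal after a permutation of rows.
The blocks have size $d\times d$ however large $s$ is. The Walsh model
of \cite{NZ} has this structure exactly, with equal blocks. In our case
the blocks differ and the individual eigenvalues cannot be found. But
the inverse and the determinant of the matrix can be read off the
blocks, and this is enough for counting.

Unless stated otherwise, $C$ and the constants implied by $O$ are
absolute.
\vspace{.2in}

{\bf 1}. Let $d\geq2$ and
$$\phi_a(z)=\frac ad+rz,\qquad a=0,\ldots,d-1,$$
so that $\delta=\log d/\log(1/r)$. Let $\tau=1+\epsilon\psi$, where
$\psi$ is holomorphic near $\bar\Omega$ and real on the real axis. We
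assume that
\begin{equation}
\label{hyp}
0<rd\leq\eta,\qquad 0<\epsilon\leq\frac{\eta}{\log d},\qquad
|\psi|\leq5,\quad |\psi'(z)-2z|\leq\frac\eta d\quad{\rm in}\ \Omega.
\end{equation}
The simplest choice is $\tau(x)=1+\epsilon x^2$. Put
$$\sigma_0=\frac12\log d,\qquad T_n=\frac{\pi d}{\epsilon r^n}.$$

\begin{theorem}
Suppose that (\ref{hyp}) holds with $\eta$ less than a certain absolute
constant. Then for every $\sigma\leq\sigma_0-1$
$$N(\sigma;0,T)\asymp T^{1+\delta},\qquad T\to\infty,$$
with constants depending on $\sigma$ and on the system. Moreover, let
$n\geq1$ and $(1-\eta/d)T_n\leq t_1<t_2\leq(1+\eta/d)T_n$. Then
\begin{equation}
\label{main}
N(\sigma_0-1;t_1,t_2)=\frac{\bar\tau}{2\pi}\,d^n(t_2-t_1)+O(d^n),
\qquad d^n=\left(\frac{\epsilon T_n}{\pi d}\right)^{\delta},
\end{equation}
and every zero counted in (\ref{main}) satisfies
$\Re s=\sigma_0+O(\eta)$.
\end{theorem}

{\sl Remarks.} Given $\delta\in(0,1)$, take $r=d^{-1/\delta}$ with $d$
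large. Then $rd\leq\eta$, so every exponent in $(1,2)$ occurs. The
conditions on $\psi$ hold in a neighborhood of $\psi=z^2$.

The suspension of the linear horseshoe over $f$ with the roof $\tau$ is
a real analytic hyperbolic flow. By (\ref{trace}) its Ruelle
zeta-function is
$$\prod_\gamma\bigl(1-e^{-s\,{\rm length}(\gamma)}\bigr)^{-1}=
\frac{\det(1-rL_s)}{Z(s)}.$$
The norm estimates below show that the numerator does not vanish at the
zeros counted in (\ref{main}), so these zeros are poles of the
zeta-function. The entropy of the flow is $h=\log d+O(\eta)$. Thus the
poles lie close to the line $\Re s=h/2$, as the conjectures in
\cite{LSZ,JN} suggest.

{\em Proof.} The upper bound is essentially known; a short proof is
given in the Appendix. The first half of what follows applies to any
$f$ and $\tau$.

For a word $w=a_1\ldots a_n$ put
$\phi_w=\phi_{a_1}\circ\ldots\circ\phi_{a_n}$. Let $H_n$ be the
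orthogonal sum of $d^n$ copies of $H$, indexed by the words of length
$n$. Below $v$ always denotes a word of length $n-1$, and $a,b$ are
letters. Define $S_n:H_n\to H_{n-1}$ and $E_n:H_{n-1}\to H_n$ by
$$(S_ng)_v(y)=\sum_be^{-s\tau_b(\phi_v(y))}g_{bv}(y),\qquad
(E_nh)_{va}=h_v\circ\phi_a.$$
The operator $S_n$ is bounded and $E_n$ is of trace class. Substitution
shows that $S_1E_1=L_s$ and $S_{n+1}E_{n+1}=E_nS_n$. Since
$\det(1-ES)=\det(1-SE)$, we have for every $n$
\begin{equation}
\label{lift}
Z(s)=\det(1-{\cal L}),\qquad {\cal L}=E_nS_n.
\end{equation}

Write $H_n=X_0\oplus X_1$, where $X_0$ consists of the constants and
$X_1$ of the functions vanishing at $0$. Then $\dim X_0=d^n$. The block
$A={\cal L}_{00}:X_0\to X_0$ is given by
\begin{equation}
\label{A}
(Ag)_{va}=\sum_be^{-s\tau_b(\phi_{va}(0))}g_{bv}.
\end{equation}
For each $v$ it sends the $d$ coordinates $bv$ to the $d$ coordinates
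$va$. So $A$ is a fixed permutation matrix times a block diagonal matrix.

Let $W$ be the operator which multiplies $g_{bv}$ by
$e^{-s\tau_b(\phi_v(0))}$. Its determinant on $X_0$ is $e^{-s\Sigma}$,
where $\Sigma=\sum_{b,v}\tau_b(\phi_v(0))$. The measure of maximal
entropy gives equal mass to the sets $\phi_{bv}(J)$, so
\begin{equation}
\label{sum}
|\Sigma-d^n\bar\tau|\leq2d^n\max_{b,v}\sup_\Omega|(\tau_b\circ\phi_v)'|.
\end{equation}

We need two lemmas. The first is the usual construction of an invariant
graph. The second is Backlund's way of using the argument principle.

\begin{lemma}
Let $G=(G_{ij})$ be a bounded operator on a direct sum $X_0\oplus X_1$ of
Banach spaces. Suppose that
$$\|G_{00}^{-1}\|\leq1/\alpha,\quad\|G_{01}\|\leq\beta,\quad
\|G_{10}\|\leq\gamma,\quad\|G_{11}\|\leq\omega\alpha,$$
where $\beta\gamma\leq\omega\alpha^2$ and $\omega\leq1/10$. Then $G$ is
similar to a block triangular operator whose diagonal blocks
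$\hat G_0,\hat G_1$ satisfy
$$\|\hat G_0-G_{00}\|\leq2\omega\alpha,\qquad
\|\hat G_1\|\leq3\omega\alpha.$$
If $G$ depends holomorphically on a parameter, with fixed
$\alpha,\beta,\gamma,\omega$, then so do $\hat G_0$ and $\hat G_1$.
\end{lemma}

{\em Proof.} For $Y:X_0\to X_1$ with $\|Y\|\leq2\gamma/\alpha$ put
$$\Phi(Y)=(G_{10}+G_{11}Y)(G_{00}+G_{01}Y)^{-1}.$$
The inverse exists and has norm at most $1/(0.8\alpha)$. Hence
$\|\Phi(Y)\|\leq1.5\gamma/\alpha$. The identity
$$\Phi(Y)-\Phi(Y')=(G_{11}-\Phi(Y')G_{01})(Y-Y')(G_{00}+G_{01}Y)^{-1}$$
shows that $\Phi$ is a contraction with ratio at most $3\omega/0.8<1/2$.
Let $Y$ be its fixed point. Conjugation by
$(x_0,x_1)\mapsto(x_0,x_1+Yx_0)$ makes $G$ triangular, with
$\hat G_0=G_{00}+G_{01}Y$ and $\hat G_1=G_{11}-YG_{01}$. The estimates
follow. Holomorphic dependence holds because $Y$ is the uniform limit of
the iterates $\Phi^j(0)$.

\begin{lemma}
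Let $\Pi$ be the rectangle $\sigma_1\leq\Re s\leq\sigma_2$,
$t_1\leq\Im s\leq t_2$, where $0<\sigma_2-\sigma_1\leq2$. Let $Q(s)$ be a
$k\times k$ matrix, holomorphic in the $5$-neighborhood of $\Pi$, with
$\|Q\|\leq e^\Lambda$ there, $\Lambda\geq1$. Suppose that
$\|Q\|\leq1/2$ for $\Re s=\sigma_2$ and $\|Q^{-1}\|\leq1/2$ for
$\Re s=\sigma_1$. Then the number of zeros of $F=\det(1-Q)$ in $\Pi$ is
$$\frac1{2\pi}\Bigl(\arg\det Q(\sigma_1+it_1)-
\arg\det Q(\sigma_1+it_2)\Bigr)+O(k\Lambda),$$
where the argument is continued along the left side of $\Pi$.
\end{lemma}

{\em Proof.} Moving the horizontal sides slightly outwards, we may
assume that $F$ has no zeros on them. On the $k\times k$ matrices with
$\|X\|\leq1/2$,
\begin{equation}
\label{arg}
\arg\det(1-X)\ \mbox{has a continuous branch bounded by}\ k\pi/6.
\end{equation}
So $\arg F$ changes by $O(k)$ along the right side. On the left side
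$F=\det(-Q)\det(1-Q^{-1})$, and (\ref{arg}) applies to the second factor.

Let $s_0$ be the right end of a horizontal side. Then
$|F(s_0)|\geq2^{-k}$, while $|F|\leq e^{2k\Lambda}$ in the disk
$|s-s_0|\leq4$. Apply Jensen's formula to the function
$$z\mapsto F(s_0+z)/F(s_0)+\overline{F(s_0+\bar z)/F(s_0)}.$$
It shows that $\Re(F/F(s_0))$ vanishes $O(k\Lambda)$ times on this side.
Hence $\arg F$ changes by $O(k\Lambda)$ along it, and the lemma is
proved.

We return to the system of Theorem 1. Let $s=\sigma+it$ satisfy
$$|\sigma|\leq\log d+10,\qquad|t-T_n|\leq\eta T_n/d+10.$$
By (\ref{hyp}) we have $s\epsilon r^n=\pi id+O(\eta)$. For $y\in\Omega$
we have $\phi_{bv}(y)=b/d+O(r)$, and so
$\psi'(\phi_{bv}(y))=2b/d+O(\eta/d)$. Therefore
$$\frac d{dy}\,s\tau_b(\phi_v(y))=s\epsilon r^n\psi'(\phi_{bv}(y))=
2\pi ib+O(\eta).$$
It follows that ${\cal L}={\cal F}VW$, where $V$ multiplies each
component by a function of the form $1+O(\eta)$, and
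$$({\cal F}g)_{va}(z)=\sum_be^{-2\pi ib(a/d+rz)}g_{bv}(a/d+rz).$$
Since $\sigma\epsilon=O(\eta)$, the entries of $W$ have moduli
$e^{-\sigma}(1+O(\eta))$.

To estimate ${\cal F}$, expand $g_{bv}(y)=\sum_jg_{bv,j}(y/2)^j$. Then
$$({\cal F}g)_{va}(z)=\sum_j\left(\frac{a/d+rz}2\right)^j
\sum_be^{-2\pi iab/d}\,e^{-2\pi ibrz}g_{bv,j}.$$
For $|z|\leq1/(rd)$ we have $|a/d+rz|\leq1$ and
$|e^{-2\pi ibrz}|\leq e^{2\pi}$. The matrix $(e^{-2\pi iab/d})$ is
$\sqrt d$ times a unitary matrix. So for these $z$ the Euclidean norm of
the vector $({\cal F}g)(z)$ is at most $C\sqrt d\,\|g\|$. As
$1/(rd)\geq1/\eta$, the Cauchy inequalities give
$$\|{\cal F}\|\leq C\sqrt d,\qquad
\|{\cal F}_{10}\|+\|{\cal F}_{11}\|\leq C\eta\sqrt d.$$
Moreover ${\cal F}_{00}=\sqrt d\,U$, where $U$ is unitary and does not
depend on $s$.

Consequently Lemma 1 applies to $G=d^{-1/2}e^s{\cal L}$ with
$\alpha=1/2$, $\beta=C$, $\gamma=C\eta$ and $\omega=O(\eta)$. Together
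with (\ref{lift}) it gives
\begin{equation}
\label{factor}
Z(s)=\det(1-Q(s))\det(1-R(s)),
\end{equation}
where $Q$ and $R$ are holomorphic, $Q$ acts on $X_0$, and
$$Q=\sqrt d\,(U+O(\eta))W,\qquad\|R\|\leq C\eta\,e^{\sigma_0-\sigma}.$$
In particular
$$\|Q\|\leq(1+C\eta)e^{\sigma_0-\sigma},\qquad
\|Q^{-1}\|\leq(1+C\eta)e^{\sigma-\sigma_0}.$$
For $\sigma\geq\sigma_0-1$ the second factor in (\ref{factor}) does not
vanish. The first factor can vanish only if $\|Q\|\geq1$ and
$\|Q^{-1}\|\geq1$, and then $\sigma=\sigma_0+O(\eta)$. By (\ref{trace})
there are no zeros with $\sigma>\log d+10$.

Now apply Lemma 2 with $\sigma_1=\sigma_0-1$, $\sigma_2=\sigma_0+1$,
$k=d^n$ and $\Lambda=O(1)$. By (\ref{arg}),
$\arg\det Q=-t\Sigma+{\rm const}+O(d^n)$. Thus
$$N(\sigma_0-1;t_1,t_2)=\frac\Sigma{2\pi}(t_2-t_1)+O(d^n).$$
By (\ref{sum}) we have $\Sigma=d^n\bar\tau+O(d^n\epsilon r^n)$, while
$t_2-t_1\leq2\pi\eta/(\epsilon r^n)$. This proves (\ref{main}).

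Finally, for large $T$ take the largest $n$ with $2T_n\leq T$. Then
$T_n\geq rT/2$. Formula (\ref{main}), applied to the whole admissible
interval, gives
$N(\sigma_0-1;0,T)\geq{\rm const}\cdot T_nd^n\geq{\rm const}\cdot
T^{1+\delta}$. The theorem is proved.
\vspace{.2in}

{\bf 2}. Now we turn to the quadratic family, with $\tau=\log|f'|$. Here
$\bar\tau$ is the Lyapunov exponent of the measure of maximal entropy.
Put $q=2\sqrt{|c|}$.

\begin{theorem}
There is an absolute constant $K$ such that the following holds for
$f(z)=z^2+c$ whenever $c<0$ and $|c|$ is large enough. If
$2\leq n\leq q/K$ and $K^2q^n\leq t_1<t_2\leq\min\{2t_1,q^{n+1}\}$, then
$$N\left(-1+\frac{\log K}{\log q};\,t_1,t_2\right)=
\frac{\bar\tau}{2\pi}\,2^n\bigl(t_2-t_1+O(1)\bigr),$$
and $2^n\asymp t_1^\delta$ with absolute constants. Furthermore,
$$N(-1;0,T)\geq T^{1+\delta}\qquad\mbox{for}\quad
c^2\leq T\leq e^{\sqrt{|c|}}.$$
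\end{theorem}

Let $X_\ell$ be the hyperbolic surface of genus zero with three funnels,
each bounded by a closed geodesic of length $\ell$. Its resonances are
the poles of the meromorphic continuation of $(\Delta-s(1-s))^{-1}$.
Let $\delta$ be the dimension of its limit set.

\begin{theorem}
If $\ell$ is large enough and $e^{2\ell}\leq T\leq\exp(e^{\ell/2})$, then
$X_\ell$ has at least $T^{1+\delta}$ resonances with $\Re s\geq-1$ and
$0<\Im s\leq T$.
\end{theorem}

{\sl Remark.} The resonances of $X_\ell$ for large $\ell$ were described
by Weich \cite{We} at bounded rescaled heights, and by Pollicott and
Vytnova \cite{PV} up to heights exponential in $\ell$. In these ranges
$T^\delta$ stays bounded, so the fractal exponent is not visible. In
Theorem 3 the factor $T^\delta$ becomes doubly exponentially large in
$\ell$.

Both theorems follow from one statement about systems with two branches,
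labelled by $b=\pm1$. Suppose that uniformly in $\Omega$
\begin{equation}
\label{two}
\begin{array}{ll}
\phi_b(0)=b+O(r),&\phi_b'=\pm r(1+O(r)),\\[2pt]
\tau_b=\log(1/r)+O(r),\qquad&\tau_b'=b\kappa(1+O(r)),
\end{array}
\end{equation}
where $r^2\leq\kappa\leq r$. The sign of $\phi_b'$ may depend on $b$.

\begin{proposition}
There is a constant $K$ with the following property for all small $r$.
Let $2\leq n\leq1/(Kr)$, $t_1<t_2\leq2t_1$, and
$$K^2r\leq\kappa r^{n-1}t_1,\qquad\kappa r^{n-1}t_2\leq1.$$
Put $\sigma_1=-1+\log K/\log(1/r)$. Then $2^n\asymp t_1^\delta$ and
\begin{equation}
\label{count}
N(\sigma_1;t_1,t_2)=\frac{\bar\tau}{2\pi}\,2^n\bigl(t_2-t_1+O(1)\bigr).
\end{equation}
Moreover, $N(-1;0,T)\geq T^{1+\delta}$ for $r^{-3}\leq T\leq e^{2/r}$.
\end{proposition}

{\em Proof.} Until $K$ is chosen, the constants do not depend on it. Let
$s=\sigma+it$ lie in the $5$-neighborhood of the rectangle
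$\sigma_1\leq\sigma\leq1$, $t_1\leq t\leq t_2$. Put
$\theta=\kappa r^{n-1}t$ and $\theta_1=\kappa r^{n-1}t_1$. Then
$t\geq1/r$, $\theta\asymp\theta_1$ and $\theta\leq1.1$.

Since $nr\leq1/K$, the chain rule gives
\begin{equation}
\label{distortion}
\phi_v'=\pm r^{n-1}(1+O(1/K)),
\end{equation}
with a sign depending only on $v$. Hence for $y\in\Omega$
\begin{equation}
\label{phase}
s\tau_b(\phi_v(y))-s\tau_b(\phi_v(0))=\pm ib\theta y\,(1+O(1/K)).
\end{equation}
By (\ref{A}) and (\ref{phase}), the block of $AW^{-1}$ corresponding to
$v$ is a $2\times2$ matrix with entries
$\exp(\mp iab\theta(1+O(1/K)))$. Its determinant is
\begin{equation}
\label{det}
\mp2i\sin2\theta+O(\theta/K).
\end{equation}
For large $K$ the modulus of (\ref{det}) is comparable to $\theta$, and
its values stay in a fixed half-plane.

The entries of $W$ have moduli $r^\sigma(1+O(r))$. So for
$G=r^{-s}{\cal L}$ we have $\|G_{00}^{-1}\|\leq C/\theta_1$. By
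(\ref{phase}) also $\|r^{-s}S_n\|\leq C$, and hence $\|G\|\leq C$. Each
$\phi_a$ maps $\Omega$ into the disk $|y|\leq3/2$, onto a set of
diameter $O(r)$. This gives $\|G_{11}\|\leq Cr$. If $g$ is constant, then
the derivatives of the components of $r^{-s}S_ng$ carry an additional
factor $O(\theta)$, so $\|G_{10}\|\leq Cr\theta_1$.

Thus Lemma 1 applies with $\alpha=\theta_1/C$ and
$\omega=O(r/\theta_1)=O(K^{-2})$. We obtain (\ref{factor}) with
$Q=A(1+O(K^{-2}))$ and
$$\|Q\|\leq Cr^\sigma,\qquad\|Q^{-1}\|\leq Cr^{-\sigma}/\theta_1,\qquad
\|R\|\leq Cr^{1+\sigma}.$$
As $r^{1+\sigma_1}=1/K$, we have $\|R\|\leq C/K$ for
$\sigma\geq\sigma_1$, and $\|Q^{-1}\|\leq C/K$ for $\sigma=\sigma_1$. Fix
$K$ so large that all the preceding estimates hold and $C/K\leq1/2$.

There are no zeros with $\sigma\geq1$, by (\ref{trace}). Apply Lemma 2
with $\sigma_2=1$ and $\Lambda=O(\log(1/r))$. By (\ref{arg}) and
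(\ref{det}) we have $\arg\det Q=-t\Sigma+{\rm const}+O(2^n)$. By
(\ref{sum}) we have $(t_2-t_1)(\Sigma-2^n\bar\tau)=O(2^n)$. Since
$\bar\tau\sim\log(1/r)$, this proves (\ref{count}).

The bounds for $\phi_b'$ in (\ref{two}) imply that
$r^{-\delta}=2e^{O(r)}$. As $nr\leq1$ and
$r^{1-n}\leq t_1\leq r^{-1-n}$, we get $2^n\asymp t_1^\delta$.

Finally, let $r^{-3}\leq T\leq e^{2/r}$. Choose $n$ so that
$2K^2r\leq\kappa r^{n-1}T<2K^2$. Then $2\leq n\leq1/(Kr)$ for small $r$.
Put $t_2=\min\{T,1/(\kappa r^{n-1})\}$ and $t_1=t_2/2$. These numbers are
admissible, and $t_2\geq T/(2K^2)$. So (\ref{count}) gives
$$N(-1;0,T)\geq{\rm const}\cdot\log(1/r)\,T^{1+\delta}\geq T^{1+\delta}$$
for small $r$. This finishes the proof.

{\em Proof of Theorem 2.} Put $r=1/q$. In the coordinate
$y=z/\sqrt{|c|}$ the map is $f(y)=(y^2-1)/(2r)$, and
$\phi_b(y)=b\sqrt{1+2ry}$. On the Julia set
$$\log|f'|=\tilde\tau\circ f,\qquad{\rm where}\quad
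\tilde\tau(y)=\log(1/r)+\frac12\log(1+2ry).$$
So $\tilde\tau$ and $\log|f'|$ have the same mean and the same sums over
cycles. By (\ref{trace}) they define the same function $Z$. The pair
$(f,\tilde\tau)$ satisfies (\ref{two}) with $\kappa=r^2$, and
Proposition 1 applies.

{\em Proof of Theorem 3.} For small $u>0$ put $\rho_0(x)=u^2/x$. Let
$\vartheta(x)=(x+\sqrt3)/(1-\sqrt3x)$, which has order $3$, and let
$\rho_j=\vartheta^j\rho_0\vartheta^{-j}$. The maps $\rho_0,\rho_1,\rho_2$
are the boundary values of reflections in three disjoint geodesics of
the upper half-plane. The words of even length in them form the group of
$X_\ell$, where $\ell$ is the translation length of $\rho_0\rho_1$.

Consider the operator
$${\cal T}_sg(x)=\sum_{i\neq j}|\rho_i'(x)|^sg(\rho_i(x)),\qquad
x\in\vartheta^j([-u,u]),$$
on functions holomorphic in the disks which have these three intervals
as diameters. The Selberg zeta-function of $X_\ell$ equals
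$\det(1-{\cal T}_s^2)$, as one sees by comparing the expansions over
cyclically reduced words; see \cite{BW,PV}. Its non-real zeros are
resonances, with the same multiplicities \cite{PP}.

The operator ${\cal T}_s$ commutes with
$g\mapsto|\vartheta'|^sg\circ\vartheta$. Its restriction to the invariant
functions is the Ruelle operator with the branches
$\phi_b=\rho_0\vartheta^b$, $b=\pm1$, and $\tau_b=-\log|\phi_b'|$. So the
corresponding function $Z$ divides the Selberg zeta-function.

Put $r=4u^2/3$ and $x=u^2y/\sqrt3$. Then
$$\phi_b(y)=\frac{b-3ry/4}{1+bry/4},\qquad
\phi_b'(y)=-\frac r{(1+bry/4)^2}.$$
Hence (\ref{two}) holds with $\kappa=r/2$. The Cantor set of this system
is one of three M\"obius equivalent parts of the limit set, so it has
dimension $\delta$. Since $\phi_1\circ\phi_{-1}=\rho_0\rho_1$, we have
$r\sim e^{-\ell/2}$. The theorem now follows from (\ref{count}), applied
as in the last step of the proof of Proposition 1.

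{\sl Remark.} The upper restriction on the height comes only from
(\ref{distortion}). For $n$ much larger than $1/r$, the sets
$\phi_v(J)$ have very different sizes. No single $n$ then makes all the
blocks of $A$ well conditioned, and our argument stops.
\vspace{.2in}

{\bf 3}. The method also applies to quantum maps. We use the definition
of Dyatlov and Jin \cite{DJ}. Fix an integer $M$, an alphabet
${\cal A}\subset\{0,\ldots,M-1\}$ of $d$ letters, and a cutoff
$\chi\in C_0^\infty((0,1))$. Let $N=M^k$ and $N'=N/M$. Denote by
$F_N=N^{-1/2}(e^{-2\pi ijl/N})_{j,l=0}^{N-1}$ the discrete Fourier
transform, and by $\chi_{N'}$ the diagonal matrix with entries
$\chi(l/N')$. The open quantum baker's map is the $N\times N$ matrix
$$B_N=F_N^*\,{\rm diag}(B^{(0)},\ldots,B^{(M-1)}),$$
where $B^{(a)}=\chi_{N'}F_{N'}\chi_{N'}$ for $a\in{\cal A}$, and
$B^{(a)}=0$ otherwise. Put $\delta=\log d/\log M$. The number of
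eigenvalues of $B_N$ outside a fixed disk centered at $0$ is
$O(N^\delta)$ \cite{DJ,Li}. The computations in \cite{NZ,DJ} suggest
that this is the true order.

\begin{theorem}
Fix $\chi$ and points $0<x_1<\ldots<x_d<1$ such that $\chi(x_i)\neq0$
and $\det(e^{2\pi ix_ix_j})\neq0$. There is a constant $C$ with the
following property. Let $M$ be large enough, and let ${\cal A}$ consist
of the integer parts of the numbers $Mx_i$. Then for every $N=M^k$,
$k\geq2$, the matrix $B_N$ has exactly $dN^\delta$ eigenvalues, counted
with multiplicity, in the annulus
$$C^{-1}M^{-1/2}\leq|\lambda|\leq CM^{-1/2}.$$
All its other eigenvalues satisfy $|\lambda|\leq CM^{-3/2}$.
\end{theorem}

{\sl Remark.} For $d=2$ the determinant is never zero, because
$0<(x_1-x_2)^2<1$.

{\em Proof.} In this proof the constants depend on $\chi$ and the $x_i$,
but not on $M$ or $k$. Put
$${\cal K}(y)=\frac1{N'}\sum_{m=0}^{N'-1}\chi(m/N')e^{2\pi imy/N'}.$$
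By the Poisson formula, ${\cal K}$ is the $N'$-periodization of a fixed
Schwartz function. So if $|\cdot|_*$ denotes the distance to $0$ on the
circle ${\bf R}/N'{\bf Z}$, then
\begin{equation}
\label{decay}
\sum_{l=0}^{N'-1}\bigl(|{\cal K}(y-l)|+|{\cal K}'(y-l)|\bigr)
(1+|y-l|_*)\leq C.
\end{equation}
The definition of $B_N$ can be written as
$$\sqrt M\,B_Nu(j)=\sum_{a\in{\cal A}}e^{2\pi iaj/M}U_a(j/M),$$
where
$$U_a(y)=\sum_{l=0}^{N'-1}{\cal K}(y-l)\chi(l/N')u(l+aN').$$
Compose these two operations in the opposite order. Since $M$ divides
$N'$, we find that $\sqrt MB_N$ has the same non-zero eigenvalues, with
multiplicities, as the operator
\begin{equation}
\label{G}
(GU)_a(y)=\sum_{l=0}^{N'-1}{\cal K}(y-l)\chi(l/N')
\sum_{b\in{\cal A}}e^{2\pi ibl/M}U_b\left(\frac{l+aN'}M\right).
\end{equation}
It acts on $d$-tuples of $C^1$ functions on the circle.

Let $P$ be the set of integers in $[0,N')$ whose $k-1$ digits in base $M$
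all belong to ${\cal A}$. Put
$$\Xi=\{p+a'/M:\ p\in P,\ a'\in{\cal A}\}=
\{(p+aN')/M:\ p\in P,\ a\in{\cal A}\}.$$
This set has $d^k$ points, and their mutual distances are at least
$1/C$. Also $P\subset[N'/C,N'-N'/C]$. Hence
\begin{equation}
\label{circle}
|l-p|\leq C|l-p|_*\qquad{\rm for}\quad0\leq l<N',\quad p\in P.
\end{equation}
Let $w(y)=1+{\rm dist}(y,\Xi)$ on the circle. We use the norm
$$\|U\|=\max_b\sup_y\frac{|U_b(y)|+|U_b'(y)|}{w(y)}.$$
Let $X_1$ consist of the tuples vanishing on $\Xi$. Let $X_0$ consist of
the tuples whose components are combinations of disjoint translates of a
fixed bump function, centered at the points of $\Xi$. The whole space is
$X_0\oplus X_1$, and the projections have norms at most $C$. The norm on
$X_0$ is equivalent to the maximum of the values on $\Xi$, and
$\dim X_0=d^{k+1}=dN^\delta$.

Put $D(l)=\min_{p\in P}|l-p|$. By (\ref{circle}),
$$D(l)\leq Cw(l)\leq Cw(y)(1+|y-l|_*).$$
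The point $(l+aN')/M$ lies within distance $D(l)/M$ of $\Xi$. So for
$U\in X_1$
$$\left|U_b\left(\frac{l+aN'}M\right)\right|\leq2\|U\|\frac{D(l)}M.$$
Here we integrate $U_b'$ when $D(l)\leq M$, and use the bound for $U_b$
otherwise. Together with (\ref{decay}) this gives
$\|G_{01}\|+\|G_{11}\|\leq C/M$. For $U\in X_0$ the functions $U_b$ and
$U_b'$ are bounded by $C\|U\|$, so $\|G_{00}\|+\|G_{10}\|\leq C$.

It remains to invert $G_{00}$. Take $U\in X_0$ and $y=p+a'/M$. In
(\ref{G}) replace the product $\chi(l/N')U_b((l+aN')/M)$ by its value at
$l=p$. Since $N'\geq M$, the product changes by at most $C\|U\||l-p|/M$.
By (\ref{decay}) and (\ref{circle}) the total error is at most
$C\|U\|/M$. The remaining sum over $l$ is
$$\sum_{l=0}^{N'-1}{\cal K}(y-l)e^{2\pi ibl/M}=\chi(b/M)e^{2\pi iby/M}.$$
Thus, up to this error, $(GU)_a(p+a'/M)$ equals
$$\chi(p/N')\sum_{b\in{\cal A}}e^{2\pi ia'b/M^2}\,\chi(b/M)\,
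e^{2\pi ibp/M}\,U_b\left(\frac{p+aN'}M\right).$$
For fixed $(a,p)$ this expression sends $d$ values, indexed by $b$, to
$d$ values, indexed by $a'$. As $(a,p)$ varies, these groups partition
both the input and the output coordinates. So we again have a block
diagonal matrix, up to a permutation.

As $M\to\infty$, the matrix $(e^{2\pi ia'b/M^2})$ tends to the invertible
matrix $(e^{2\pi ix_ix_j})$. Each of the numbers $p/N'$ and $b/M$ is
within $2/M$ of some $x_i$, so the values of $\chi$ above are bounded
away from $0$. Hence $\|G_{00}^{-1}\|\leq C$ for large $M$. Lemma 1
applies with $\omega=O(1/M)$. It gives
$\|\hat G_0\|+\|\hat G_0^{-1}\|\leq C$ and $\|\hat G_1\|\leq C/M$, which
proves the theorem.
\vspace{.2in}

{\bf Appendix.} We derive the upper bound in Theorem 1 from
(\ref{lift}); the argument is that of \cite{GLZ,SZ}. Here the constants
depend on the system and on the strip. Let $\Re s$ be bounded, and let
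$n\geq1$ be the least integer with $r^n|s|\leq1$. The functions
$\tau_b\circ\phi_v$ are real at $0$, and their derivatives are $O(r^n)$.
So the multipliers in $S_n$ are bounded in $\Omega$, and $\|S_n\|\leq C$.
The operator $E_n$ is an orthogonal sum of $d^{n-1}$ copies of $E_1$.
Therefore the trace norm of ${\cal L}$ is at most $Cd^n$, and
$$\log|Z(s)|\leq Cd^n\leq C(1+|s|^\delta).$$
By (\ref{trace}) we have $|Z|\geq1/2$ on some vertical line far to the
right. Jensen's formula, in disks of a fixed radius centered on this
line, gives $N(\sigma;t,t+1)\leq C(1+|t|^\delta)$. Summing over $t$ we
obtain $N(\sigma;0,T)=O(T^{1+\delta})$.

\begin{thebibliography}{99}
\bibitem{AFW} J.-F. Arnoldi, F. Faure, T. Weich, Asymptotic spectral gap
and Weyl law for Ruelle resonances of open partially expanding maps,
Ergodic Theory Dynam. Systems 37 (2017), 1--58.
\bibitem{BW} D. Borthwick, T. Weich, Symmetry reduction of holomorphic
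iterated function schemes and factorization of Selberg zeta functions,
J. Spectr. Theory 6 (2016), 267--329.
\bibitem{Ch} H. Christianson, Growth and zeros of the zeta function for
hyperbolic rational maps, Canad. J. Math. 59 (2007), 311--331.
\bibitem{DJ} S. Dyatlov, L. Jin, Resonances for open quantum maps and a
fractal uncertainty principle, Comm. Math. Phys. 354 (2017), 269--316.
\bibitem{ELS} A. Eremenko, G. Levin, M. Sodin, On the distribution of
zeros of a Ruelle zeta-function, arXiv:1707.03441.
\bibitem{GLZ} L. Guillop\'e, K. Lin, M. Zworski, The Selberg zeta
function for convex co-compact Schottky groups, Comm. Math. Phys. 245
(2004), 149--176.
\bibitem{GZ} L. Guillop\'e, M. Zworski, The wave trace for Riemann
surfaces, Geom. Funct. Anal. 9 (1999), 1156--1168.
\bibitem{JN} D. Jakobson, F. Naud, On the critical line of convex
co-compact hyperbolic surfaces, Geom. Funct. Anal. 22 (2012), 352--368.
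\bibitem{LSY} G. Levin, M. Sodin, P. Yuditski, A Ruelle operator for a
real Julia set, Comm. Math. Phys. 141 (1991), 119--132.
\bibitem{Li} Z. Li, Weyl laws for open quantum maps, J. Spectr. Theory 12
(2022), 1541--1566.
\bibitem{LSZ} W. Lu, S. Sridhar, M. Zworski, Fractal Weyl laws for
chaotic open systems, Phys. Rev. Lett. 91 (2003), 154101.
\bibitem{NZ} S. Nonnenmacher, M. Zworski, Distribution of resonances for
open quantum maps, Comm. Math. Phys. 269 (2007), 311--365.
\bibitem{PP} S. J. Patterson, P. Perry, The divisor of Selberg's zeta
function for Kleinian groups, Duke Math. J. 106 (2001), 321--390.
\bibitem{PV} M. Pollicott, P. Vytnova, Zeros of the Selberg zeta function
for symmetric infinite area hyperbolic surfaces, Geom. Dedicata 201
(2019), 155--186.
\bibitem{Ru} D. Ruelle, Zeta-functions for expanding maps and Anosov
flows, Invent. Math. 34 (1976), 231--242.
\bibitem{Sj} J. Sj\"ostrand, Geometric bounds on the density of
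resonances for semiclassical problems, Duke Math. J. 60 (1990), 1--57.
\bibitem{SZ} J. Strain, M. Zworski, Growth of the zeta function for a
quadratic map and the dimension of the Julia set, Nonlinearity 17 (2004),
1607--1622.
\bibitem{We} T. Weich, Resonance chains and geometric limits on Schottky
surfaces, Comm. Math. Phys. 337 (2015), 727--765.
\end{thebibliography}

\end{document}
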